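\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{corollary}[theorem]{{\sc Corollary}}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathcal E_h}
\newcommand{\CC}{\mathcal C}
\newcommand{\CL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{The optimal geometric rigidity estimate\\ for closed convex shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider shells of thickness $h$ around an arbitrary smooth closed surface of
positive Gaussian curvature. We prove that, for deformations that do not turn the
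shell inside out, the best constant in the nonlinear rigidity estimate of
Friesecke, James and M\"uller has the exact order $h^{-2}/\log(1/h)$. Thus it
scales neither like the constant of a plate, $h^{-2}$, nor like the Korn constant
of the shell, $h^{-1}$. The upper bound follows the scheme of the first-and-a-half
Korn inequality of Grabovsky and Harutyunyan. The logarithm is gained by finding a
length scale at which the Gaussian curvature of the deformed shell is nearly
correct in $L^1$. The lower bound comes from an isometric immersion of the
mid-surface with two conical points. As a by-product we show that Cohn-Vossen's
rigidity theorem breaks down exactly when the second derivatives are in weak $L^2$.
\end{abstract}

\section{Introduction}
\label{sec:1}
The geometric rigidity estimate of Friesecke, James and M\"uller \cite{fjm} is the
basic tool in the derivation of plate and shell theories from nonlinear
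elasticity. It says that for a bounded Lipschitz domain $\Omega\subset\R^3$ and
every $Y\in H^1(\Omega;\R^3)$
\begin{equation}
\label{fjm}
\min_{Q\in SO(3)}\int_\Omega|\nabla Y-Q|^2\le C(\Omega)\int_\Omega\dist^2(\nabla Y,SO(3)).
\end{equation}
Its linearization at the identity is the first Korn inequality. If $\Omega$ is a
shell of thickness $h$, then $C(\Omega)\le Ch^{-2}$ \cite{fjmm}, which is optimal
for plates. In the linear inequality curvature improves the constant. Under
suitable boundary conditions it is of order $h^{-3/2}$ when exactly one principal
curvature vanishes \cite{gh}, $h^{-4/3}$ for negative Gaussian curvature, and
$h^{-1}$ for positive Gaussian curvature \cite{har17}. The last result was extended
to closed convex shells in \cite{yao18}.

The asymptotics of the best constant in the nonlinear estimate for shells is posed
as an open problem in \cite{har18,har20,ahh}. Yao \cite{yao19} showed that the
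three Korn scalings are lower bounds, and recorded the expectation that they are
the true ones. Chen and Yao \cite{cy25,cy26} have obtained improved upper bounds for
classes of parabolic and hyperbolic shells. For convex shells we know of no
published upper bound better than $h^{-2}$.

In this paper we solve the problem for all closed shells of positive curvature. One
elementary obstruction must be set aside first. By Cohn-Vossen's theorem the
mid-surface is rigid up to rotations \emph{and reflections}. A reflection of the
mid-surface is realized by turning the shell inside out. This costs only bending
energy, of order $h^3$, and forces $C(\Omega)\ge ch^{-2}$ without any change of
shape. One must therefore either count everted states as rigid or exclude them. We
prove that in both formulations the best constant is of order
\[
\frac1{h^2\log(1/h)}.
\]
In particular, the least energy needed to change the shape of a closed convex shell
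by a small fixed amount is of order $h^3\log(1/h)$. For comparison, Pogorelov's
mirror buckling \cite{pog88} costs $h^{5/2}$.

Our starting point is the idea of Grabovsky and Harutyunyan \cite{gh} to split a
Korn inequality in two. A ``first-and-a-half'' inequality bounds the gradient in
terms of the strain and the displacement, and the curvature is then used to bound
the displacement. A nonlinear first-and-a-half inequality was proved in
\cite{har20}. We show that the scheme closes for small energies. For larger energies
the first of the two inequalities has to be improved by a logarithm, and this is the
main part of the work. The bending energy is shared by about $\log(1/h)$ dyadic
scales, so one of them carries little of it. After mollification at that scale the
deformed mid-surface has almost the right Gaussian curvature in $L^1$. It then lies
almost entirely on its convex hull, for which an elliptic estimate is available.

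Several ingredients have a history. Commutator estimates for mollified isometric
immersions are due to Conti, De Lellis and Sz\'ekelyhidi \cite{cds}, and the square
summability over scales is of the type found by Dorronsoro \cite{dor}. Olbermann
\cite{olb} used the Gaussian curvature to prove logarithmic lower bounds for a sheet
with a disclination. Recent bounds for sheets with conical boundary data or defects
are in \cite{cd,kmp}. In those problems the data prescribe the singularity, while
here nothing is prescribed. Comparing the total curvature of a surface with that of
its convex hull is classical \cite{cl}. Our ansatz rests on Pogorelov's solution of
the Weyl problem in Riemannian spaces \cite{pog73}, which we apply in a branched
double cover of $\R^3$.

\section{Preliminaries}
\label{sec:2}
Throughout, $S\subset\R^3$ is a closed connected $C^\infty$ surface with Gaussian
curvature $K>0$ and outward unit normal $n$. The shell and its energy are
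\[
S_h=\{x+tn(x):x\in S,\ |t|<h/2\},\qquad \E(Y)=\int_{S_h}\dist^2(\nabla Y,SO(3)).
\]
The letters $C$, $c$, $h_0$ denote positive constants that depend only on $S$. We
always assume $h<h_0$ and write $\Lambda=\log(1/h)$. The symbol $\|\cdot\|$ is the
$L^2$ norm on a surface, $\|\cdot\|_h$ is the norm of $L^2(S_h)$, and $|G|$ is the
area of a set $G$. Functions on $S$ are extended to $S_h$ independently of $t$.

For $y:S\to\R^3$ we regard the tangential gradient $\nabla y$ as a $3\times3$ matrix
annihilating $n$. Thus $\nabla x=P=I-n\otimes n$. The induced metric is
$g_y=\nabla y^T\nabla y$, and $g=P$ is the metric of $S$. If $y=x+u$, then
\begin{equation}
\label{metric}
g_y-g=2e(u)+\nabla u^T\nabla u,\qquad e(u)=\sym(P\nabla u).
\end{equation}
We put $a_y=\min_{R\in SO(3)}|\nabla y-RP|$, so that $|g_y-g|\le C(a_y+a_y^2)$.

For $Q\in O(3)$ let
\[
F_Q(x)=QP+(\det Q)\,Qn\otimes n
\]
be the rotation that agrees with $Q$ on $T_xS$. If $\det Q=1$, then $F_Q=Q$. If
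$\det Q=-1$, then $F_Q$ is, up to $O(h)$, the gradient of the eversion
$x+tn\mapsto Q(x-tn)$. We define the class of non-everting deformations by
\[
V_h=\Big\{Y\in H^1(S_h;\R^3):\ \det\int_S\bar Y\otimes n\ge0\Big\},\qquad
\bar Y(x)=\frac1h\int_{-h/2}^{h/2}Y(x+tn)\,dt .
\]
For $\bar Y=Qx+b$ the matrix $\int_S\bar Y\otimes n$ is $Q$ times the volume enclosed
by $S$.

We will use the following mollifier. Fix $\phi\in C_c^\infty(-1,1)$ with $\phi\ge0$
and $\phi(0)>0$. Let $Tf(x)=T^\ell f(x)$ be the average of $f$ over $S$ with the
weight $\phi(|x-\cdot|^2/\ell^2)$. In each chart of a fixed finite atlas
\[
Tf(x)=\int k(x,\zeta)f(x-\ell\zeta)\,d\zeta,\qquad\int k(x,\zeta)\,d\zeta=1,
\]
where $k$ is smooth uniformly in $\ell$ and vanishes for $|\zeta|\ge C_0$. Let $T_i$
and $T_{ij}$ be the operators with kernels $\partial_{x_i}k$ and
$\partial_{x_i}\partial_{x_j}k$. Then
\begin{equation}
\label{moll}
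(Tf)_{,i}=Tf_{,i}+T_if,\qquad (Tf)_{,ij}=Tf_{,ij}+T_if_{,j}+T_jf_{,i}+T_{ij}f,
\end{equation}
where $Tf_{,i}$ means $T(f_{,i})$. The kernels of $T_i$ and $T_{ij}$ have mean zero, so
\begin{equation}
\label{moll2}
\|Tf-f\|+\|T_if\|+\|T_{ij}f\|\le C\ell\|\nabla f\|.
\end{equation}
Also $\|\nabla Tf\|\le C\|f\|/\ell$. The first lemma is the usual passage to the
mid-surface \cite{fjm,fjmm}.

\begin{lemma}
\label{lem:red}
Let $Y\in H^1(S_h;\R^3)$ and $M=h^{-3}\E(Y)$. There exist a smooth $y:S\to\R^3$ and
$Q_0\in SO(3)$ such that
\begin{equation}
\label{red1}
\|\nabla y-Q_0P\|_{H^1}\le C\sqrt M,\qquad \|a_y\|+\|\nabla y-\nabla\bar Y\|\le Ch\sqrt M,
\end{equation}
\begin{equation}
\label{red2}
h^{-1}\|\nabla Y-F_Q\|_h^2\le C(\|\nabla y-QP\|^2+h^2M)\quad\text{for all }Q\in O(3).
\end{equation}
\end{lemma}
\begin{proof}
Take a partition of unity $\chi_i$ with $|\nabla\chi_i|\le C/h$, subordinate to a
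cover of $S$ by discs of radius $h$ with bounded overlap. The parts of $S_h$ over the
concentric discs of radius $3h$ are uniformly bi-Lipschitz images of a cube of side
$h$. On them (\ref{fjm}) holds with a uniform constant and gives rotations $R_i$.
For $F=\sum\chi_iR_i$, comparison of neighboring rotations and summation give
\[
h^{-1}\|\nabla Y-F\|_h^2+\|\dist(F,SO(3))\|^2+h^2\|\nabla F\|^2\le Ch^2M.
\]
By the Poincar\'e inequality $\|F-Q_0\|_{H^1}\le C\sqrt M$ for some $Q_0\in SO(3)$.
The matrix $\nabla\bar Y$ is the $t$-average of $\nabla Y(P+t\nabla n)$, and $t$ has
mean zero. Hence $\|\nabla\bar Y-FP\|\le Ch\sqrt M$.

Thus the gradient of $v=\bar Y-Q_0x$ is the sum of a field of size $C\sqrt M$ in
$H^1$ and a field of size $Ch\sqrt M$ in $L^2$. By (\ref{moll}) and (\ref{moll2}),
$y=Q_0x+T^hv$ satisfies (\ref{red1}). Finally, $|R-F_Q|\le C|RP-QP|$ for every
$R\in SO(3)$, since both $R$ and $F_Q$ are rotations. This gives (\ref{red2}).
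\end{proof}

We also need two known forms of the rigidity of $S$, one linear and one nonsmooth.

\begin{lemma}
\label{lem:lin}
Suppose that $u\in H^1(S;\R^3)$ satisfies
\begin{equation}
\label{norm}
\int_Su=0,\qquad\int_S\nabla u:WP=0\quad\text{for all skew-symmetric }W.
\end{equation}
Then $\|u\|\le C\|e(u)\|$.
\end{lemma}
\begin{proof}
Write $u=v+wn$ with $v$ tangent. Then $e(u)=e(v)+w\nabla n$. For nonzero tangent
vectors $a,b$ the tensor $\sym(a\otimes b)$ is nonzero and not definite, so it is not
a multiple of $\nabla n$. Therefore the component of $e(v)$ orthogonal to $\nabla n$
is an elliptic operator in $v$, and
$\|v\|_{H^1}+\|w\|\le C(\|e(u)\|+\|v\|)$. Solutions of $e(u)=0$ are smooth. They have
the form $Wx+b$ by the infinitesimal rigidity of ovaloids \cite[Chapter 12]{spi}. The
conditions (\ref{norm}) exclude these fields, and are continuous in $L^2$ after an
integration by parts. The usual compactness argument removes the term $\|v\|$.
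\end{proof}

Observe that the second condition in (\ref{norm}) holds for $u=y-x$ whenever $Q=I$
minimizes $\|\nabla y-QP\|$ over $SO(3)$.

\begin{lemma}
\label{lem:cv}
Let $y:S\to\R^3$ be $1$-Lipschitz for the intrinsic distance of $S$. Suppose that
$y(S)$ is the boundary of a convex body and $|y(S)|\ge|S|$. Then $y=Qx+b$ with
$Q\in O(3)$.
\end{lemma}
\begin{proof}
A $1$-Lipschitz surjection between compact Alexandrov spaces without boundary, of
equal dimension and volume, is an isometry \cite{li}. So $y$ is an intrinsic isometry
between closed convex surfaces. By Pogorelov's uniqueness theorem
\cite[Chapter III]{pog73}, every such map is induced by an isometry of $\R^3$.
\end{proof}

\section{Main results}
\label{sec:3}
The first theorem shows that the Korn scaling $h^{-1}$ is valid as long as
$\E(Y)=O(h^4)$.

\begin{theorem}
\label{th:1}
For every $Y\in H^1(S_h;\R^3)$
\[
\min_{Q\in SO(3)}\|\nabla Y-Q\|_h^2\le C\left(\frac{\E(Y)}h+\frac{\E(Y)^2}{h^5}\right).
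\]
\end{theorem}

The next theorem is our main estimate.

\begin{theorem}
\label{th:2}
For every $Y\in H^1(S_h;\R^3)$
\begin{equation}
\label{main}
\min_{Q\in O(3)}\|\nabla Y-F_Q\|_h^2\le\frac{C}{h^2\log(1/h)}\,\E(Y).
\end{equation}
For every $Y\in V_h$
\begin{equation}
\label{main2}
\min_{Q\in SO(3)}\|\nabla Y-Q\|_h^2\le\frac{C}{h^2\log(1/h)}\,\E(Y).
\end{equation}
\end{theorem}

Both inequalities are sharp, for every $S$.

\begin{theorem}[Optimality]~
\label{th:3}
\begin{enumerate}
\item[(i)] There exist two points $x^\pm\in S$ and a Lipschitz map $y:S\to\R^3$, not of
the form $Qx+b$ with $Q\in O(3)$, that is a smooth isometric immersion of
$S\setminus\{x^\pm\}$ and satisfies $|\nabla^2y(x)|\le C/\dist(x,\{x^\pm\})$.
\item[(ii)] There exist $Y^h\in V_h$ such that
\[
\E(Y^h)\le Ch^3\log(1/h),\qquad\min_{Q\in O(3)}\|\nabla Y^h-F_Q\|_h^2\ge ch.
\]
\end{enumerate}
\end{theorem}

Isometric immersions of $S$ are known to be convex, hence rigid, in the classes
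$W^{2,2}$ \cite{hv} and $C^1\cap W^{1+2/3,3}$ \cite{nn}. Our results identify the
critical integrability of the second derivatives.

\begin{corollary}
\label{cor}
Suppose that $y\in W^{2,1}(S;\R^3)$, $g_y=g$ a.e., and
$|\{|\nabla^2y|>\lambda\}|=o(\lambda^{-2})$ as $\lambda\to\infty$. Then $y=Qx+b$ with
$Q\in O(3)$. For every $S$ this is false with $O(\lambda^{-2})$ in place of
$o(\lambda^{-2})$.
\end{corollary}

\begin{remark}
Let $S'\subset S$ be a Lipschitz domain whose closure is not all of $S$. Let
$Y\in H^1(S'_h;\R^3)$ be the identity on the lateral boundary. Then
\[
\int_{S_h'}|\nabla Y-I|^2\le\frac C{h^2\log(1/h)}\int_{S_h'}\dist^2(\nabla Y,SO(3)).
\]
Indeed, extend $Y$ by the identity, apply (\ref{main}), and use
$\|F_Q-I\|\le C\|F_Q-I\|_{L^2(S\setminus S')}$. The last bound is clear if $\det Q=1$.
If $\det Q=-1$ it follows by compactness, since $F_Q$ is not constant on any open
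set. We do not claim sharpness for clamped shells.
\end{remark}

\begin{remark}
As in (\ref{fjm}), deformations are not required to be injective, and those in
Theorem~\ref{th:3} are not. We do not know whether injectivity improves the constant.
\end{remark}

\section{Proofs of Theorems~\ref{th:1} and \ref{th:2}}
\label{sec:4}
Let $M$, $y$ and $Q_0$ be as in Lemma~\ref{lem:red}. By (\ref{red2}) it is enough to
estimate $\|\nabla y-QP\|$. Rotating $Y$, we may assume that the minimum of this
quantity over $SO(3)$ is attained at $I$. Then $|Q_0-I|\le C\sqrt M$. After a
translation, $u=y-x$ satisfies (\ref{norm}) and
\begin{equation}
\label{H2}
\|u\|_{H^2}\le C\sqrt M .
\end{equation}

\subsection{Small energies}
\begin{proof}[Proof of Theorem~\ref{th:1}]
From (\ref{H2}) we get
\begin{equation}
\label{half}
\|\nabla u\|^2=-\int_Su\cdot\Delta u\le C\|u\|\sqrt M.
\end{equation}
Since $h\sqrt M$ is the mean size of the strain, this is the first-and-a-half
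inequality of \cite{gh,har20} written on the mid-surface.

It remains to bound the displacement. By (\ref{metric}) and $a_y\le|\nabla u|$ we have
$|e(u)|\le C(a_y+|\nabla u|^2)$. Lemma~\ref{lem:lin} and Ladyzhenskaya's inequality
$\|f\|_{L^4}^2\le C\|f\|\|f\|_{H^1}$ give
\[
\|u\|\le C(h\sqrt M+\|\nabla u\|_{L^4}^2)\le C(h+\|\nabla u\|)\sqrt M.
\]
Inserting this in (\ref{half}) we obtain $\|\nabla u\|^2\le C(h+\|\nabla u\|)M$. Hence
$\|\nabla u\|^2\le C(hM+M^2)$, and (\ref{red2}) finishes the proof.
\end{proof}

\subsection{The choice of a length scale}
Theorem~\ref{th:1} implies Theorem~\ref{th:2} only for $M\lesssim1/\Lambda$. The next
lemma deals with larger energies. We write $K_z$ for the Gaussian curvature of an
immersion $z$.

\begin{lemma}
\label{lem:scale}
There exists $\eta_0>0$ with the following property. Let $\eta^2=M/\Lambda$ and
suppose that $1/\Lambda\le\eta\le\eta_0$. Then for some
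$\ell\in[h^{1/5},h^{1/10}]$ the map $z=T^\ell y$ is an immersion, and
\[
\|\nabla z-\nabla y\|+\|g_z-g\|_{L^\infty}+\|K_z-K\|_{L^1}\le C\eta^2.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the scale.} Expand $u=\sum u_j\varphi_j$ in orthonormal eigenfunctions,
$-\Delta\varphi_j=\lambda_j^2\varphi_j$, $\lambda_j>0$. Put
\[
\mu(\ell)=\sum_j\lambda_j^4|u_j|^2\min\{\ell\lambda_j,(\ell\lambda_j)^{-1}\}.
\]
Then $\int_0^\infty\mu(\ell)\,d\ell/\ell=2\|\Delta u\|^2\le CM$. The interval
$[h^{1/5},h^{1/10}]$ has logarithmic length $\Lambda/10$, so it contains an $\ell$ with
$\mu(\ell)\le C\eta^2$. Fix this $\ell$. We call a quantity \emph{negligible} if it is
$O(\ell^{1/2}\Lambda^2)$. Since $\eta\ge1/\Lambda$, negligible quantities are
$O(\eta^2)$. Also $\ell\le\eta$.

Let $u^\flat$ and $u^\sharp$ be the parts of $u$ with $\lambda_j\le1/\ell$ and
$\lambda_j>1/\ell$. By the definition of $\mu$,
\[
\|u^\flat\|_{H^s}\le C_s\eta\ell^{2-s}\quad(s\ge5/2),\qquad\|\nabla u^\sharp\|\le C\eta\ell.
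\]
Put $y^\flat=x+u^\flat$. By Agmon's inequality
$\|f\|_{L^\infty}^2\le C\|f\|_{H^{1/2}}\|f\|_{H^{3/2}}$ we get
\begin{equation}
\label{low}
\|y^\flat\|_{C^2}+\|y^\flat\|_{H^3}\le C\eta/\ell.
\end{equation}

From now on we work in a chart, where $D$ denotes the coordinate gradient. For a
point $x$ let $q^x$ be the second-order Taylor polynomial of $y^\flat$ at $x$, and set
\[
r^x=y-q^x,\qquad\beta(x)^2=\ell^{-2}\int_{|\zeta|<C_0}|Dr^x(x-\ell\zeta)|^2d\zeta .
\]
Then
\begin{equation}
\label{beta}
\|\beta\|\le C\eta,\qquad\|\beta\|_{L^\infty}\le C\eta/\ell.
\end{equation}
Indeed, $r^x=u^\sharp+(y^\flat-q^x)$. For the first term both bounds follow from
$\|\nabla u^\sharp\|\le C\eta\ell$. For the second, fix $\zeta$. By Taylor's formula the
function $x\mapsto D(y^\flat-q^x)(x-\ell\zeta)$ is bounded by
$C\ell^2\|y^\flat\|_{H^3}$ in $L^2$ and by $C\ell\|y^\flat\|_{C^2}$ in $L^\infty$, and
(\ref{low}) applies.

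\emph{Step 2: commutators.} For a map $f$ into $\R^3$ we have the identity
\begin{equation}
\label{null}
[f]:=f_{,11}\cdot f_{,22}-|f_{,12}|^2=\CL g_f,\qquad
\CL\gamma:=\gamma_{12,12}-\tfrac12\gamma_{11,22}-\tfrac12\gamma_{22,11},
\end{equation}
where $(g_f)_{ij}=f_{,i}\cdot f_{,j}$. Let
$\langle f,f'\rangle=T(f\cdot f')-Tf\cdot Tf'$. This bilinear expression does not
change when constants are added to $f$ and $f'$. We claim that, pointwise,
\begin{align}
|\langle y_{,i},y_{,j}\rangle|&\le C\eta^2,\label{c0}\\
|\langle y_{,im},y_{,j}\rangle+\langle y_{,i},y_{,jm}\rangle|&\le C\eta\beta,\label{c1}\\
|\langle y_{,11},y_{,22}\rangle-\langle y_{,12},y_{,12}\rangle|&\le C\beta^2.\label{c2}
\end{align}
Fix $x$ and write $y=q+r$ with $q=q^x$, $r=r^x$. Subtracting an affine map from $y$ and
$q$, we may assume that $Dq(x)=0$. By (\ref{low}), $|Dq|+\ell|D^2q|\le C\eta$ on the
support of the kernel. The root mean square of $Dr$ there is at most
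$C\ell\beta\le C\eta$. This proves (\ref{c0}).

Since $D^2q$ is constant, all second derivatives of $y$ in (\ref{c1}) and (\ref{c2})
may be replaced by those of $r$. Integrating by parts in $\zeta$ we find, at the
point $x$,
\[
|Tr_{,ij}|\le C\beta,\qquad|T(r_{,im}\cdot q_{,j})|\le C\eta\beta,\qquad
|T(Dg_r)|\le C\ell\beta^2,\qquad|T(D^2g_r)|\le C\beta^2.
\]
The first three bounds give (\ref{c1}), because
$r_{,im}\cdot r_{,j}+r_{,i}\cdot r_{,jm}=(g_r)_{ij,m}$ and $\ell\beta\le C\eta$. The
first and the last give (\ref{c2}), because $[r]=\CL g_r$.

\emph{Step 3: the geometry of $z$.} By (\ref{red1}), $\|g_y-g\|_{L^1}\le Ch\Lambda$.
We move derivatives to the kernel and use $h\ell^{-4}\le\ell$ and the smoothness of
$g$. This shows that
\begin{equation}
\label{neg1}
\|T(D^mg_y)-D^mg\|_{L^\infty}\le C\ell\Lambda,\qquad m=0,1,2.
\end{equation}
Next, $\|y\|_{C^{1/2}}\le C\|y\|_{H^2}\le C\sqrt\Lambda$. By (\ref{moll}) and
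(\ref{moll2}),
\begin{equation}
\label{neg2}
\|Dz-T(Dy)\|_{L^\infty}+\|D^2z-T(D^2y)\|+\|Dz-Dy\|\le C\ell^{1/2}\sqrt\Lambda.
\end{equation}
From (\ref{c0}), (\ref{neg1}) and (\ref{neg2}) we conclude that $Dz$ is bounded and
$\|g_z-g\|_{L^\infty}\le C\eta^2$. In particular $z$ is an immersion if $\eta_0$ is
small.

Again by (\ref{neg1}) and (\ref{neg2}), the commutator in (\ref{c1}) equals
$(g-g_z)_{ij,m}$ up to an error negligible in $L^2$. The commutator in (\ref{c2})
equals $\CL g-[z]$ up to an error negligible in $L^1$. Hence, by (\ref{beta}),
\begin{equation}
\label{almost}
\|Dg_z-Dg\|+\|[z]-\CL g\|_{L^1}\le C\eta^2.
\end{equation}
Splitting $z_{,ij}$ into normal and tangential parts gives the Gauss equation
\[
K_z\det g_z=[z]-g_z^{ij}(\Gamma_{11i}\Gamma_{22j}-\Gamma_{12i}\Gamma_{12j}),
\]
where the $\Gamma_{ijm}=z_{,ij}\cdot z_{,m}$ are linear combinations of the entries of
$Dg_z$. The same equation holds for $S$ itself, with $\CL g$ in place of $[z]$.
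Subtracting and using (\ref{almost}), we obtain $\|K_z-K\|_{L^1}\le C\eta^2$.
\end{proof}

\subsection{Conclusion of the proof}
We need the following stability estimate, in which the thickness no longer appears.
Its proof is given in Section~\ref{sec:5}.

\begin{theorem}
\label{th:2d}
There exists $\delta_0>0$ such that every smooth immersion $z:S\to\R^3$ with
\[
\delta:=\|g_z-g\|_{L^\infty}+\|K_z-K\|_{L^1}\le\delta_0
\]
satisfies $\displaystyle\min_{Q\in O(3)}\|\nabla z-QP\|^2\le C\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:2}]
The right-hand sides of (\ref{main}) and (\ref{main2}) equal $Ch\eta^2$, where
$\eta^2=M/\Lambda$. Let $\eta_0$ be small. If $\eta\le1/\Lambda$, then $M\le1/\Lambda$
and Theorem~\ref{th:1} gives both inequalities. If $\eta\ge\eta_0$, both follow from
$\|\nabla Y-I\|_h^2\le2\E(Y)+Ch$.

In the remaining case Lemma~\ref{lem:scale} and Theorem~\ref{th:2d} provide
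$Q\in O(3)$ with $\|\nabla y-QP\|^2\le C\eta^2$. Then (\ref{red2}) gives (\ref{main}).
Moreover, by (\ref{red1}) and the Poincar\'e inequality, $\int_S\bar Y\otimes n$
differs from a fixed positive multiple of $Q$ by at most $C\eta_0$. So $\det Q=1$ if
$Y\in V_h$, which proves (\ref{main2}).
\end{proof}

\section{The two-dimensional stability estimate}
\label{sec:5}
In this section we prove Theorem~\ref{th:2d}. Let $N$ be the unit normal of $z$
determined by the orientation of $S$. Let $\CC$ be the convex hull of $z(S)$. It has
interior points, since a closed surface cannot be immersed in a plane. Let $\sigma$ be
its surface area measure, that is, the image of the area of $\partial\CC$ under the
outer normal map. We refer to \cite{sch} for standard facts about convex bodies.

\begin{lemma}
\label{lem:hull}
If $\delta_0$ is small, then $\CC$ contains a ball of radius $c$, and there is a Borel
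set $G\subset S$ with the following properties.
\begin{enumerate}
\item[(a)] $z(G)\subset\partial\CC$ and
$|S\setminus G|+|\partial\CC\setminus z(G)|\le C\delta$.
\item[(b)] For $x\in G$ the body $\CC$ has a unique outer normal $\nu(x)$ at $z(x)$. The
map $\nu$ is a bijection of $G$ onto a set of full measure in $\Sp$. We denote its
inverse by $\omega\mapsto x_\omega$.
\item[(c)] There is a sign $s=\pm1$ such that $\nu=sN$ on $G$ outside a set of area
$C\delta$.
\item[(d)] For Borel functions $\psi$ on $G$ and $f$ on $\Sp$, bounded by $1$,
\begin{equation}
\label{change}
\Big|\int_{\Sp}\psi(x_\omega)\,d\omega-\int_G\psi K\Big|\le C\delta,\qquad
\Big|\int_{\Sp}f\,d\sigma-\int_{\Sp}\frac{f(\omega)}{K(x_\omega)}\,d\omega\Big|\le C\delta.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G_0=\{x:z(x)\in\partial\CC,\ K_z(x)>0\}$. For $x\in G_0$ the only supporting plane
at $z(x)$ is the tangent plane, so $\nu(x)=\pm N(x)$ is well defined. If $\pm\omega$
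are regular values of $N$, then a maximum point of $z\cdot\omega$ lies in $G_0$. By
Sard's theorem $\nu(G_0)$ has full measure. The map $\nu$ is continuous and locally
injective on $G_0$. We can therefore choose a Borel set $G\subset G_0$ on which it is
injective and has the same image. This proves (b). Note that $z$ is injective on $G$
too, because $z(x)$ determines $\nu(x)$.

By the area formula, $\int_{\Sp}\psi(x_\omega)d\omega=\int_G\psi K_z\,dA_z$, where $dA_z$
is the area element of $g_z$. This gives the first inequality in (\ref{change}). Taking
$\psi=1$ and using $\int_SK=4\pi$, we get $\int_{S\setminus G}K\le C\delta$. Hence
$|S\setminus G|\le C\delta$.

The projection of $\CC$ along a unit vector $v$ has area
\[
\frac12\int_{\Sp}|\omega\cdot v|\,d\sigma\ge c\int_G|\nu\cdot v|K\ge c.
\]
Since $\operatorname{diam}\CC\le C$, all widths of $\CC$ are bounded below, and so $\CC$
contains a ball of radius $c$. Averaging over the concentric ball of half the radius,
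we find a point $o\notin z(S)$ in it with
\[
\int_{S\setminus G}|z-o|^{-2}\le C\delta.
\]
The smooth map $\Phi=(z-o)/|z-o|$ from $S$ to $\Sp$ then satisfies
$|\Phi(S\setminus G)|\le C\delta$. The radial projection from $o$ is a bi-Lipschitz map
of $\partial\CC$ onto $\Sp$, with uniform constants. Hence $\Phi$ is injective on $G$
and $|\Phi(G)|\ge c$. For small $\delta$ some regular value of $\Phi$ therefore has
exactly one preimage. So $\Phi$ has degree $s=\pm1$ and is onto. It follows that
$\partial\CC\setminus z(G)$ projects into $\Phi(S\setminus G)$, which completes the
proof of (a).

At $x\in G$ the Jacobian of $\Phi$ has the sign of $N\cdot(z-o)$, which is the sign of
$N\cdot\nu$. If $\Phi(x)\notin\Phi(S\setminus G)$, this sign must be $s$. This proves (c).

Finally, (a) gives $\int f\,d\sigma=\int_Gf(\nu)+O(\delta)$. The second inequality in
(\ref{change}) now follows from the first, applied to $f(\nu)/K$.
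\end{proof}

The next lemma takes the place of (\ref{half}). It too bounds the gradient by the
displacement, but the energy enters only through $\delta$.

\begin{lemma}
\label{lem:second}
There exists $c_1>0$ such that if $u=z-x$ and
$\delta+\|u\|_{L^\infty}+\|\nabla u\|\le c_1$, then
\begin{equation}
\label{second}
\|\nabla u\|^2\le C(\|u\|^2+\delta).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: support functions.} Let $p$ and $p_0$ be the support functions of $\CC$
and of the body bounded by $S$, and let $f=p-p_0$. Put $\xi_\omega=n^{-1}(\omega)$. The
surface area measure of $S$ is $d\sigma_0=d\omega/K(\xi_\omega)$. We claim that, with
norms taken on $\Sp$,
\begin{equation}
\label{mink}
\|\nabla f\|^2\le C\|f\|^2+C\Big|\int_{\Sp}f\,d(\sigma-\sigma_0)\Big|.
\end{equation}
Suppose first that $p$ is smooth, and write $H[p]=\nabla^2p+pI\ge0$. Then
$d\sigma=\det H[p]\,d\omega$ and
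\[
\det H[p]-\det H[p_0]=A:H[f],\qquad A=\tfrac12\operatorname{cof}H[p+p_0]\ge cI.
\]
The tensor $A$ is divergence free, so
\[
\int f\,d(\sigma-\sigma_0)=\int(f^2\tr A-A\nabla f\cdot\nabla f)\,d\omega.
\]
Here $\tr A=\frac12\Delta(p+p_0)+p+p_0$, and $p+p_0$ is bounded in $W^{1,\infty}$.
Integration by parts gives $\int f^2\tr A\le C(\|f\|\|\nabla f\|+\|f\|^2)$, and
(\ref{mink}) follows. For a general $\CC$ we approximate by smooth convex bodies. The
support functions converge uniformly and the surface area measures converge weakly, so
(\ref{mink}) persists.

\emph{Step 2: the normal.} Put
\[
L^2=\int_{\Sp}|x_\omega-\xi_\omega|^2d\omega,\qquad U^2=\int_{\Sp}|u(x_\omega)|^2d\omega.
\]
By (\ref{change}), $U^2\le C(\|u\|^2+\delta)$. The gradient of the $1$-homogeneous
extension of a support function is the point of support. Hence for a.e.\ $\omega$
\begin{equation}
\label{supp}
\nabla f(\omega)+f(\omega)\omega=z(x_\omega)-\xi_\omega=u(x_\omega)+x_\omega-\xi_\omega,
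\end{equation}
and so $L\le\|f\|_{H^1}+U$. The component of (\ref{supp}) along $\omega$ reads
\[
(\xi_\omega-x_\omega)\cdot\omega=u(x_\omega)\cdot\omega-f(\omega).
\]
Since $K>0$, the left-hand side is comparable to $|x_\omega-\xi_\omega|^2$. Also
$\|f\|_{L^\infty}\le\|u\|_{L^\infty}\le c_1$. We conclude first that
$|x_\omega-\xi_\omega|^2\le Cc_1$, and then that
\begin{equation}
\label{fL2}
\|f\|\le U+C\sqrt{c_1}\,L.
\end{equation}
By (\ref{change}) and the smoothness of $1/K$, the last integral in (\ref{mink}) is at
most $C(\|f\|L+\delta)$ in absolute value. Therefore
$L^2\le C(U^2+\|f\|^2+\|f\|L+\delta)$. For small $c_1$, (\ref{fL2}) gives
$L^2\le C(\|u\|^2+\delta)$.

Since $|\nu(x_\omega)-n(x_\omega)|=|n(\xi_\omega)-n(x_\omega)|\le C|x_\omega-\xi_\omega|$,
Lemma~\ref{lem:hull} yields
\begin{equation}
\label{normal}
\|sN-n\|^2\le C(\|u\|^2+\delta).
\end{equation}
On the other hand $\|N-n\|\le C\|\nabla u\|\le Cc_1$. Hence $s=1$.

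\emph{Step 3: the rotation about the normal.} At each point $\nabla z$ is within
$C\delta$ of $RP$ for a rotation $R$ with $Rn=N$. Write $R=R_1R_2$, where $R_2$ is a
rotation about $n$ and $|R_1-I|\le C|N-n|$. Then
\[
\nabla u=(R_2-I)P+E,\qquad|E|\le C(|N-n|+\delta).
\]
A plane rotation satisfies $|R_2-I|^2=2\det(R_2-I)$. Consequently, in a positive
orthonormal tangent frame,
\[
|\nabla u|^2\le2\,n\cdot(u_{,1}\times u_{,2})+C|E|(|\nabla u|+|E|).
\]
By Stokes' theorem, the integral of $n\cdot(u_{,1}\times u_{,2})$ over $S$ is at most
$C\|u\|\|\nabla u\|$. Thus $\|\nabla u\|^2\le C(\|u\|^2+\|E\|^2)$, and (\ref{normal})
gives (\ref{second}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2d}]
Suppose that there are immersions $z_j$ with $\delta_j\le\delta_0$ and
\[
d_j^2:=\min_{Q\in O(3)}\|\nabla z_j-QP\|^2>j\delta_j.
\]
The $d_j$ are bounded, so $\delta_j\to0$. Composing with isometries of $\R^3$, we may
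assume that the minimum is attained at $I$ and that $u_j=z_j-x$ satisfies (\ref{norm}).

Along a subsequence $z_j$ converges uniformly to a $1$-Lipschitz map $z_\infty$. The
hulls $\CC_j$ converge to a convex body $\CC_\infty$ containing a ball. By
Lemma~\ref{lem:hull}(a), every point of $S$ is a limit of points of $G_j$, and every
point of $\partial\CC_\infty$ is a limit of points of $z_j(G_j)$. Hence
$z_\infty(S)=\partial\CC_\infty$. Moreover,
$|\partial\CC_\infty|=\lim|\partial\CC_j|=|S|$. By Lemma~\ref{lem:cv},
$z_\infty=Qx+b$ with $Q\in O(3)$. Since $\nabla z_j\rightharpoonup QP$ and
$\|\nabla z_j\|\to\|QP\|$, the gradients converge strongly. Thus $d_j\to0$. The $u_j$ are
uniformly Lipschitz and have mean zero, so $u_j\to0$ uniformly as well.

Lemma~\ref{lem:second} now gives $\|u_j\|\ge cd_j$ for large $j$. A subsequence of
$u_j/d_j$ therefore converges weakly in $H^1$ to a field $u_\infty\ne0$ that satisfies
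(\ref{norm}). By (\ref{metric}),
\[
\|e(u_j)\|_{L^1}\le C(\delta_j+d_j^2)=o(d_j).
\]
So $e(u_\infty)=0$, which contradicts Lemma~\ref{lem:lin}.
\end{proof}

\section{Proofs of Theorem~\ref{th:3} and Corollary~\ref{cor}}
\label{sec:6}
For the unit sphere, with the metric $ds^2+\sin^2s\,d\theta^2$, the immersion in part
(i) is explicit:
\[
y(s,\theta)=\Big(\tfrac12\sin s\cos2\theta,\ \tfrac12\sin s\sin2\theta,\
\int_0^s\sqrt{1-\tfrac14\cos^2\tau}\,d\tau\Big).
\]
It wraps the sphere twice around a classical spindle of constant curvature. We may
view it as an embedded convex surface in the double cover of $\R^3$ branched along the
axis. In this form the example extends to surfaces with no symmetry.

\subsection{Convex surfaces in a branched cover}
Fix $x_0\in S$. Choose Cartesian coordinates so that the $x_3$-axis is parallel to
$n(x_0)$, misses $x_0$, and meets the open body bounded by $S$. Let $\X$ be the space
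with cylindrical coordinates $r\ge0$, $\theta\in\R/4\pi\mathbb Z$, $x_3\in\R$ and metric
$dr^2+r^2d\theta^2+dx_3^2$. Let $Z=\{r=0\}$ be its axis, and let
\[
\Pi(r,\theta,x_3)=(r\cos\theta,r\sin\theta,x_3).
\]
The map $\Pi$ is isometric on each wedge of opening at most $\pi$. Two points of $\X$
are joined by a unique shortest path. It is a segment in such a wedge if their angular
distance is less than $\pi$, and it passes through $Z$ otherwise.

We smooth the axis. Let $\X_\ep$ be the same set with the metric
$\alpha(r/\ep)^2dr^2+r^2d\theta^2+dx_3^2$, where $\alpha$ is smooth and nonincreasing,
$\alpha=2$ near $0$, and $\alpha=1$ on $[1,\infty)$. Near $Z$ this metric is Euclidean in
the cylindrical coordinates $(2r,\theta/2,x_3)$. The horizontal factor has curvature
$\alpha'/(\ep r\alpha^3)\le0$. So $\X_\ep$ is a smooth, complete, simply connected
manifold of nonpositive curvature. Its distance exceeds that of $\X$ by at most $2\ep$.

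We use two published theorems about three-dimensional manifolds of this kind.
\begin{itemize}
\item (Pogorelov \cite[Chapter VI]{pog73}; see also \cite{lab}.) A sphere with a smooth
metric of positive curvature has a smooth isometric immersion into such a manifold,
with any prescribed value and isometric differential at one point.
\item (Alexander \cite{ale}.) A closed connected surface immersed in such a manifold with
definite second fundamental form is embedded and bounds a convex body.
\end{itemize}
Fix a lift of $x_0$ to $\X$. For small $\ep$ the first theorem gives isometric immersions
$\iota_\ep:S\to\X_\ep$ that take $x_0$ to this lift, and such that
$y_\ep=\Pi\circ\iota_\ep$ satisfies
\begin{equation}
\label{jet}
y_\ep(x_0)=x_0,\qquad\nabla y_\ep(x_0)=P.
\end{equation}
By the Gauss equation the second fundamental form of $\iota_\ep$ is definite. So
$\iota_\ep$ is an embedding onto the boundary of a convex body $\CC_\ep\subset\X_\ep$.
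The following bound is a version of Pogorelov's interior estimate.

\begin{lemma}
\label{lem:pog}
At points with $r\ge2\ep$ the principal curvatures of $\partial\CC_\ep$ are at most $C/r$.
\end{lemma}
\begin{proof}
Fix $\theta_0$ and let $\varphi=r\cos(\theta-\theta_0)-\ep$. The set
$\{|\theta-\theta_0|<\pi/2,\ \varphi>0\}$ is a Euclidean half-space, on which $\varphi$ is
affine with unit gradient. On the part of the surface in this half-space let $b_{ij}$ be
the second fundamental form, with eigenvalues $\kappa_1\ge\kappa_2>0$. Then
$\kappa_1\kappa_2=K$ and $\varphi\le C$. It suffices to show that $\varphi\kappa_1\le C$.

The maximum of $\varphi\kappa_1$ is attained at a point where $\varphi>0$. Take a
principal frame there and extend it by parallel transport along geodesics from that
point. Then $\log b_{11}+\log\varphi$ has a local maximum. Denoting covariant derivatives
by additional indices, we get $b_{11i}/\kappa_1=-\varphi_i/\varphi$ and
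\begin{equation}
\label{max}
0\ge\sum_i\frac1{\kappa_i}\left(\frac{b_{11ii}}{\kappa_1}-\frac{b_{11i}^2}{\kappa_1^2}
+\frac{\varphi_{ii}}\varphi-\frac{\varphi_i^2}{\varphi^2}\right).
\end{equation}
By the Codazzi and Ricci identities, $b_{ijm}$ is symmetric and
$b_{1122}=b_{2211}+K(\kappa_1-\kappa_2)$. Differentiating $\log\det b=\log K$ twice gives
\[
\sum_i\frac{b_{ii11}}{\kappa_i}=(\log K)_{11}+\sum_{i,j}\frac{b_{ij1}^2}{\kappa_i\kappa_j}
\ge-C+\frac{b_{111}^2}{\kappa_1^2}+\frac{2b_{112}^2}{\kappa_1\kappa_2}.
\]
We also have $|\varphi_{ii}|\le\kappa_i$ and $\varphi_2^2/\varphi^2=b_{112}^2/\kappa_1^2$.
On substitution in (\ref{max}) the terms with $b_{111}$ and $b_{112}$ cancel, leaving
\[
0\ge\kappa_1-\kappa_2-\frac C{\kappa_1}-\frac2\varphi-\frac1{\kappa_1\varphi^2}.
\]
Multiplying by $\kappa_1\varphi^2$ we get $(\varphi\kappa_1)^2\le C+2\varphi\kappa_1$, as
required.
\end{proof}

Along a sequence $\ep\to0$ the maps $\iota_\ep$ converge uniformly to a $1$-Lipschitz map
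$\iota:S\to\X$, and the $\CC_\ep$ converge in the Hausdorff sense to a compact convex set
$\CC\subset\X$. Put $y=\Pi\circ\iota$ and $S^*=\iota^{-1}(\X\setminus Z)$.

On compact subsets of $S^*$, Lemma~\ref{lem:pog} and $\kappa_1\kappa_2=K$ bound the
principal curvatures from both sides. The Monge--Amp\`ere equation for a local graph
representation is then uniformly elliptic, and interior regularity gives smooth
convergence. Thus $y$ is a smooth isometric immersion of $S^*$. It satisfies (\ref{jet})
and
\begin{equation}
\label{D2y}
|\nabla^2y|\le C/(r\circ\iota).
\end{equation}

Away from $Z$ we are dealing locally with convergent Euclidean convex sets. Hence compact
subsets of $(\operatorname{int}\CC)\setminus Z$ lie in $\operatorname{int}\CC_\ep$ for small
$\ep$, and $\partial\CC\setminus Z=\iota(S^*)$. Near each point of $\iota(S^*)$ the set
$\CC$ contains a curved patch of surface. It therefore has interior points there, and
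its boundary locally coincides with the patch. In summary, $\partial\CC\setminus Z$ is a
smooth surface with curvature at least $\min K$, and interior points are dense in
$\CC\setminus Z$.

We must rule out that the surface slips off the axis in the limit.

\begin{lemma}
\label{lem:axis}
The axis $Z$ meets the interior of $\CC$.
\end{lemma}
\begin{proof}
Let $J=\CC\cap Z$. Let $\Theta\subset\R/4\pi\mathbb Z$ be the nonempty set of values of
$\theta$ on $\CC\setminus Z$.

\emph{Step 1: $J$ is a segment of positive length.} Suppose that $J$ has at most one
point. If two elements of $\Theta$ were more than $\pi$ apart, shortest paths between
suitable interior points of $\CC$ would cross $Z$ at different heights. So $\Theta$ has
diameter at most $\pi$. As the circle has length $4\pi$, it lies in an arc of length $\pi$.
Therefore $\CC'=\Pi(\CC)$ is a Euclidean convex body whose interior misses the $x_3$-axis,
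and $y(S)=\partial\CC'$.

The part of $\partial\CC_\ep$ in $\{r<s\}$ has area at most $Cs$. Indeed,
$\CC_\ep\cap\{r\le s\}$ is a convex subset of a solid cylinder with boundary area at most
$Cs$, and the nearest-point projection onto a convex set in $\X_\ep$ is $1$-Lipschitz. Away
from $Z$ the area measures of the convex surfaces converge. Letting $\ep\to0$ and then
$s\to0$, we get $|S|\le|\partial\CC'|$.

By Lemma~\ref{lem:cv} and (\ref{jet}), $y$ is the identity or the reflection in the tangent
plane at $x_0$. Both maps preserve the $x_3$-axis. So this axis meets the interior of
$\CC'$, a contradiction.

\emph{Step 2: $\Theta$ is the whole circle.} Shifting $x_3$, assume that
$J\supset\{|x_3|\le2l\}$ with $l>0$. For $\theta\in\Theta$, the corresponding half-plane
contains a triangle in $\CC$ with base $J$. The relative interior of this triangle lies in
$\operatorname{int}\CC$, because $\partial\CC\setminus Z$ is strictly convex. Hence $\Theta$
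is open.

If $\Theta$ is not the whole circle, we may shift $\theta$ so that $0\notin\Theta$ and
$(0,\theta_1)\subset\Theta$ for some $\theta_1>0$. Use Cartesian coordinates in the wedge
$0\le\theta\le\pi/2$. For each small $s>0$, the triangle in the half-plane $x_2=sx_1$
contains all points of that half-plane over the rectangle $0<x_1<4t$, $|x_3|<l$, for some
$t>0$. On this rectangle the function
\[
w(x_1,x_3)=\min\{x_2\ge0:(x_1,x_2,x_3)\in\CC\}
\]
is convex, and $0<w\le4st$. Its graph lies in $\partial\CC\setminus Z$, so
$\det D^2w\ge\min K$. On the smaller rectangle $t<x_1<3t$, $|x_3|<l/2$, convexity gives
$|w_{,1}|\le4s$ and $|w_{,3}|\le8st/l$. Computing the area of its image under $Dw$, we find
\[
2tl\min K\le128s^2t/l.
\]
This is false for small $s$.

Thus $\CC$ contains triangles with base $J$ in the eight half-planes $\theta=m\pi/2$. Their
convex hull contains a neighborhood of the midpoint of $J$.
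\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}(i)]
By Lemma~\ref{lem:axis}, after a shift of $x_3$ a cylinder $B=\{r\le\rho,\ |x_3|\le\rho\}$
lies in $\operatorname{int}\CC$. For small $\ep$ its lateral surface lies in $\CC_\ep$. Its
horizontal diameters are geodesics of $\X_\ep$, so $B\subset\CC_\ep$.

Over the disc $\{r<\rho\}$ the surface $\partial\CC_\ep$ consists of the graphs of a concave
and a convex function, both bounded uniformly in $\ep$. A geodesic starting in
$\{r\le\rho/2\}$ stays in the disc for a length $\rho/2$, so both functions are uniformly
Lipschitz on $\{r\le\rho/2\}$. Let $x_\ep^\pm$ be the two points of $\iota_\ep^{-1}(Z)$.
Lifting radial segments to the graphs, we get
\[
\dist(x,\{x_\ep^\pm\})\le C\,r(\iota_\ep(x)).
\]
For $r\ge\rho/2$ this bound is trivial. It passes to the limit along a subsequence with
$x^\pm_\ep\to x^\pm$. Hence $S^*=S\setminus\{x^\pm\}$, and (\ref{D2y}) gives the required
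bound on $\nabla^2y$.

Finally, $|y_\ep|\ge\rho$ on $S$. The positive $x_1$-axis lifts to two geodesic rays from the
center of $B$. Each of them leaves $\CC_\ep$ exactly once, transversally, and $\Pi$ preserves
orientation. So $y_\ep/|y_\ep|$ has degree $\pm2$, and so does its uniform limit $y/|y|$. For
a map $Qx+b$ this degree would be $0$ or $\pm1$.
\end{proof}

\subsection{The ansatz}
\begin{proof}[Proof of Theorem~\ref{th:3}(ii) and Corollary~\ref{cor}]
Let $y\in W^{2,1}(S;\R^3)$ satisfy $g_y=g$ and
$|\{|\nabla^2y|>\lambda\}|=O(\lambda^{-2})$. Let $N$ be its unit normal, so that
$R=\nabla y+N\otimes n\in SO(3)$. The distribution function of $|\nabla N|$ obeys the same
bound. By Lipschitz truncation (see \cite[Appendix]{fjm}) there are maps $N^h$ with
\[
|N^h|\le1,\qquad|\nabla N^h|\le\frac Ch,\qquad
|\{N^h\ne N\}|\le Ch\int_{\{|\nabla N|>1/h\}}|\nabla N|=O(h^2).
\]
It follows that
\[
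\|\nabla N^h\|^2\le\int_S\min\{|\nabla N|,C/h\}^2+O(1)=O(\Lambda).
\]
We use the Kirchhoff--Love ansatz $Y^h(x+tn)=y(x)+tN^h(x)$. Its thickness average is $y$, and
\[
\nabla Y^h=(\nabla y+t\nabla N^h)(I+t\nabla n)^{-1}+N^h\otimes n.
\]
Hence $|\nabla Y^h-R|\le C(h+h|\nabla N^h|+|N^h-N|)$, and
\begin{equation}
\label{ans}
\E(Y^h)\le\|\nabla Y^h-R\|_h^2=O(h^3\Lambda).
\end{equation}

Now take $y$ from part (i). Replacing $y$ by $-y$ if necessary, we have $Y^h\in V_h$. Since
$y$ is not of the form $Qx+b$, we have $\min_{Q\in O(3)}\|R-F_Q\|>0$. Together with
(\ref{ans}) this proves part (ii). The same $y$ proves the last assertion of the corollary.

If instead $|\{|\nabla^2y|>\lambda\}|=o(\lambda^{-2})$, the same computation gives
$o(h^3\Lambda)$ in (\ref{ans}). Then (\ref{main}) implies $\min_{Q\in O(3)}\|R-F_Q\|^2=o(1)$
as $h\to0$. The left-hand side does not depend on $h$, so it vanishes. Thus $\nabla y=QP$ for
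some $Q\in O(3)$, and $y=Qx+b$.
\end{proof}

\end{document}
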